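\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\res}{{\upharpoonright}}

\begin{document}

\title{The independence of the Kadison-Singer restriction problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a model of ZFC in which every pure state on $\B(\ell_2)$ is multiplicative on some masa. Akemann and Weaver showed that the continuum hypothesis yields a pure state which is multiplicative on no masa. Thus the question, raised by Kadison and Singer in 1959, of whether every pure state on $\B(\ell_2)$ extends a pure state of a masa is independent of ZFC.
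\end{abstract}

\maketitle

\section*{Background}

Recall that a masa of the algebra $\B(\ell_2)$ of bounded operators on the separable Hilbert space is a maximal abelian self-adjoint subalgebra. The pure states of a masa are its multiplicative states, and each of them extends to a pure state on $\B(\ell_2)$. In \cite{ks}, Kadison and Singer asked two questions about these extensions. The first, whether they are unique when the masa is atomic, was answered positively by Marcus, Spielman and Srivastava \cite{mss}. The second, which we call the restriction problem, asks whether all pure states arise in this way:
\begin{center}
\emph{Is every pure state on $\B(\ell_2)$ multiplicative on some masa?}
\end{center}
Anderson \cite{anderson-conjecture} conjectured a strong positive answer, namely that every pure state is a limit, along an ultrafilter, of the vector states given by an orthonormal basis.

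Akemann and Weaver \cite{akemann-weaver} answered the restriction problem negatively under the continuum hypothesis (CH). Several related constructions, first carried out under CH, were later obtained in ZFC. Bice and Koszmider \cite{bice-koszmider} did this for the Akemann-Doner algebra and for a version of Anderson's non-liftable commuting projections in the Calkin algebra \cite{anderson-pathology}. Koszmider did it for non-liftable masas of the Calkin algebra generated by projections \cite{koszmider-masas}. Closest to our subject, Koszmider \cite{koszmider-pure} refuted Anderson's conjecture in ZFC, which by \cite{mss} gives a pure state that is multiplicative on no \emph{atomic} masa. He left open whether that state can be multiplicative on a non-atomic masa. For earlier results under hypotheses weaker than CH, see Section 12.5 of \cite{farah-book}.

We show in Theorem \ref{main} that the Akemann-Weaver theorem can not be proved in ZFC. Consistently, every pure state on $\B(\ell_2)$ is multiplicative on some masa, and so the restriction problem is independent of ZFC. No large cardinals are used. In our model any countably many singular pure states, Koszmider's among them, are multiplicative on one and the same non-atomic masa. This also says something about the Calkin algebra. Anderson proved under CH that each of its states is multiplicative on one of its masas (Theorem 9 of \cite{anderson-pathology}). In our model this holds for pure states with a masa that has a commutative lifting, since masas of $\B(\ell_2)$ map onto masas of the Calkin algebra \cite{johnson-parrott}.

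The proof passes through a statement $(*)$ about finitely additive measures on $\N$. It provides functions which vary so slowly that their level sets commute with all operators, as far as a given state can tell. In Sections 1 and 2 we derive the positive answer from $(*)$. In Sections 3 to 5 we force $(*)$ over an arbitrary model of CH.

The forcing builds on two known ideas. One is to tie coordinates to each other instead of fixing them, which we take from Shelah's model with no nowhere dense ultrafilters \cite{shelah}; see also Cancino-Manr\'iquez and Zapletal \cite{cancino-zapletal}. The other is to use a countable support product with the Sacks property and a pigeonhole argument, as in Chodounsk\'y and Guzm\'an's proof that there may be no P-points \cite{chodounsky-guzman}. No results from these papers are needed. For the basic theory of forcing we refer to \cite{kunen}.

\section{Slow Functions}

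We let $\N=\{0,1,\ldots\}$, identify $b\in\N$ with $\{0,\ldots,b-1\}$, and write $\Z$ for the ideal of subsets of $\N$ of asymptotic density zero. By a \emph{measure on $\N$} we mean a finitely additive probability measure which is defined on all subsets of $\N$ and vanishes on finite sets. A \emph{gauge} is an increasing $f:\N\to\N$ with $f(k)>k$ for all $k$.

\begin{definition}
Let $f$ be a gauge. A function $g:\N\to\N$ is $f$-slow on $X\subseteq\N$ if, for all $k,k'\in X$,
\[f(g(k))\leq k\qquad\text{and}\qquad k\leq k'\leq f(k)\ \Rightarrow\ g(k)=g(k').\]
Given a measure $\nu$ on $\N$, we call $g$ $\nu$-slow if, for every gauge $f$ and every $\epsilon>0$, it is $f$-slow on some $X$ with $\nu(X)>1-\epsilon$.
\end{definition}

Note that being $f$-slow becomes stronger as $f$ increases. The statement we will force is the following.
\begin{equation}\tag{$*$}
\parbox{0.8\textwidth}{For every measure $\nu$ on $\N$ there is a $\nu$-slow function $g$ such that $\nu(g^{-1}[S])=0$ for all $S\in\Z$.}
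\end{equation}

Let $(\mathbf e_k)$ be the standard basis of $\ell_2$, and let $P_X$ be the projection onto $\ell_2(X)$, for $X\subseteq\N$. A state $\phi$ on $\B(\ell_2)$ is \emph{singular} if it vanishes on the compact operators. In that case $\nu_\phi(X)=\phi(P_X)$ defines a measure on $\N$. For $g:\N\to\N$ and $T\in\B(\ell_2)$ put
\[\Phi_g(T)=\sum_{v\in\N}P_{g^{-1}(v)}TP_{g^{-1}(v)},\]
where the sum converges strongly.

\begin{proposition}\label{pinching}
If $\phi$ is a singular state and $g$ is $\nu_\phi$-slow then $\phi=\phi\circ\Phi_g$. If $\phi$ is also pure then $\nu_\phi(g^{-1}[Y])\in\{0,1\}$ for all $Y\subseteq\N$.
\end{proposition}

\begin{proof}
Let $T$ have matrix $(T_{kl})$. We start with the standard approximation of $T$ by a banded operator. Choose a gauge $f$ such that
\[\sum_{l>f(k)}\bigl(|T_{kl}|^2+|T_{lk}|^2\bigr)<2^{-k}\]
for all $k$. The entries $T_{kl}$ with $l>f(k)$ or $k>f(l)$ form a Hilbert-Schmidt operator $C$, and $\Phi_g(C)$ is Hilbert-Schmidt too. So it suffices to show that $\phi$ vanishes on $R=(T-C)-\Phi_g(T-C)$. If $g$ is $f$-slow on $X$ then $P_XRP_X=0$, so the Cauchy-Schwarz inequality gives
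\[|\phi(R)|\leq2\|R\|\,\nu_\phi(\N\setminus X)^{1/2}.\]
The right hand side can be made arbitrarily small.

Now let $Q=P_{g^{-1}[Y]}$. As $\Phi_g(QTQ^\perp)=\Phi_g(Q^\perp TQ)=0$, we have
\[\phi(T)=\phi(QTQ)+\phi(Q^\perp TQ^\perp)\]
for all $T$. If $0<\phi(Q)<1$, this expresses $\phi$ as a proper convex combination of two states which differ at $Q$.
\end{proof}

\section{The Masa Construction}

Let $\mu$ be the usual product measure on $2^\N$, with Rademacher functions $r_n(x)=(-1)^{x(n)}$. Enumerate the finite binary sequences as $(\sigma_v)_{v\in\N}$, in order of length, and put
\[C_v=\{x\in2^\N:\sigma_v\subseteq x\},\qquad L_n=\{v:|\sigma_v|=n\}.\]
The $L_n$ are consecutive intervals of length $2^n$, so $S\in\Z$ if and only if $2^{-n}|S\cap L_n|\to0$.

\begin{theorem}\label{masa}
Assume $(*)$. For any singular pure states $\phi_1,\phi_2,\ldots$ on $\B(\ell_2)$ there is a unitary $W:\ell_2\to L_2(\mu)$ such that every $\phi_j$ is multiplicative on the non-atomic masa $W^*L_\infty(\mu)W$.
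\end{theorem}

\begin{proof}
Apply $(*)$ to $\nu=\sum_j2^{-j}\nu_{\phi_j}$. The resulting $g$ is as in $(*)$ for each $\nu_{\phi_j}$ as well. Choose $n_0<n_1<\ldots$ with $n_k\geq|\sigma_{g(k)}|$, and define
\[W_0\mathbf e_k=\mu(C_{g(k)})^{-1/2}\,1_{C_{g(k)}}\,r_{n_k}.\]
For $k<l$, the function $r_{n_l}$ is independent of $1_{C_{g(k)}}1_{C_{g(l)}}r_{n_k}$. So these vectors are orthonormal, and $W_0$ extends to an isometry from $\ell_2$ into $L_2(\mu)$.

Fix $\phi=\phi_j$ and a measurable $E\subseteq2^\N$, and let $T=W_0^*1_EW_0$. We claim that $\phi(T)\in\{0,1\}$. Let $\mu_v$ be $\mu$ conditioned on $C_v$. The functions $r_{n_k}$ with $g(k)=v$ are independent signs with respect to $\mu_v$. Hence, for any finitely supported unit vector $\xi\in\ell_2(g^{-1}(v))$, the function $h=\sum_k\xi_kr_{n_k}$ satisfies $\int|h|^4d\mu_v\leq3$, and
\[\langle T\xi,\xi\rangle=\int_E|h|^2d\mu_v\leq\sqrt{3\mu_v(E)}.\]
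The same argument applies to the complement of $E$, so
\begin{equation}\label{blocks}
\bigl(1-\sqrt{3(1-\mu_v(E))}\bigr)P_{g^{-1}(v)}\leq P_{g^{-1}(v)}TP_{g^{-1}(v)}\leq\sqrt{3\mu_v(E)}\,P_{g^{-1}(v)}.
\end{equation}

Take $0<\epsilon<1/2$ and partition $\N$ into
\[Y_0=\{v:\mu_v(E)<\epsilon\},\qquad Y_1=\{v:\mu_v(E)>1-\epsilon\}\]
and the remaining set $S$. By the martingale convergence theorem, $\sum_{v\in L_n}\mu_v(E)1_{C_v}$ converges to $1_E$ almost everywhere, which implies $S\in\Z$. Thus $\nu_\phi(g^{-1}[S])=0$. By Proposition \ref{pinching}, $\phi(T)=\phi(\Phi_g(T))$, and one of $g^{-1}[Y_0]$ and $g^{-1}[Y_1]$ has $\nu_\phi$-measure $1$. Now \eqref{blocks} gives $\phi(T)\leq\sqrt{3\epsilon}$ or $\phi(T)\geq1-\sqrt{3\epsilon}$. As $\epsilon$ was arbitrary, the claim follows.

It remains to replace $W_0$ by a unitary. In an uncountable almost disjoint family, only countably many sets have positive $\nu$-measure. So there is an infinite $X\subseteq\N$ with $\nu(X)=0$. Let $W$ agree with $W_0$ on $\ell_2(\N\setminus X)$ and map $\ell_2(X)$ isometrically onto the orthogonal complement of $W_0[\ell_2(\N\setminus X)]$, which is separable and infinite dimensional. As $\phi_j(P_X)=0$, we have
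\[\phi_j(W^*1_EW)=\phi_j(W_0^*1_EW_0)\in\{0,1\}\]
for all $j$ and $E$. A state on $L_\infty(\mu)$ which takes only the values $0$ and $1$ on projections is multiplicative.
\end{proof}

\section{Systems of Patterns}

Our forcing will add sets $s(k)\subseteq\omega_2\times\N$, for $k\in\N$, and the candidates for $g$ will be the functions $g_\alpha(k)=\min\{v:(\alpha,v)\in s(k)\}$. A condition will list finitely many possibilities for $s$ on each of a sequence of intervals. In this section we say what it means for such a list to be large.

For countable $J\subseteq\omega_2$ we write $\hat J=J\times\N$. A \emph{complex on $J$} is a non-empty family $\HH$ of finite subsets of $\hat J$, closed under taking subsets, such that
\begin{equation}\label{complex}
\{v\in\N:u\cup\{(\alpha,v)\}\in\HH\}\notin\Z\qquad\text{for all }u\in\HH\text{ and }\alpha\in J.
\end{equation}
Fix $J$ and $\HH$ for the rest of this section. For finite $F\subseteq\hat J$, let
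\[\Lambda_F=\{(u,a):a\subseteq u\subseteq F,\ u\in\HH\},\]
so that $1\leq|\Lambda_F|\leq3^{|F|}$. A \emph{pattern} on a finite interval $I\subseteq\N$ is a function from $I$ to the subsets of $\hat J$. Set operations on set-valued functions are performed pointwise.

\begin{definition}\label{systems} $ $
\begin{itemize}
\item A type is a pair $\tau=(F,b)$, where $F\subseteq\hat J$ is finite, $b\in\N$ and $b\geq|\Lambda_F|$.
\item An option of type $\tau$ is a surjection $Y=(U,A):b\to\Lambda_F$.
\item A system of type $\tau$ on $I$ is a map $\Sigma$ from the options of type $\tau$ to the patterns on $I$ which has the form
\[\Sigma(U,A)(k)=A(c(k))\cup w_U(k).\]
Here $c:I\to b$ is fixed, and $w_U(k)\subseteq\hat J\setminus F$ depends only on $U$ and $k$.
\item A set $O$ of patterns on $I$ is $\tau$-rich if it includes the range of a system of type $\tau$.
\item $O^\tau$ is the set of those $o\in O$ such that, for every option $Y$ of type $\tau$, there is a system $\Sigma$ of type $\tau$ with range in $O$ and $\Sigma(Y)=o$.
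\end{itemize}
\end{definition}

One can think of $U$ as the room reserved inside $F$, and of $A$ as the part of it which is used. What happens outside $F$ may depend on the former but not on the latter. This is what will allow us to amalgamate conditions in Lemma \ref{twins}.

Two operations on systems will be used repeatedly. Systems of the same type on consecutive intervals can be \emph{concatenated}, by evaluating them all at the same option. And a system can be \emph{padded}, by taking the union of each of its patterns with one fixed pattern which involves only ordinals outside $J$. Both operations give a system of the same type. In the second case the complex may be replaced by any complex on a larger set whose trace on $\hat J$ is $\HH$.

Next we pass from one type to a smaller one. Let $(F,b)$ and $(F',b')$ be types with $F'\subseteq F$, and let $d:b\to b'$. For $u'\in\HH$ with $u'\subseteq F'$, put
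\[\Lambda_F(u')=\{(u,a)\in\Lambda_F:u\cap F'=u',\ a\cap F'=\emptyset\}.\]
This set is non-empty. If $U'$ is the first coordinate of an option of type $(F',b')$, a \emph{lift} of $U'$ is a function $(U,D):b\to\Lambda_F$ which maps $d^{-1}(y)$ onto $\Lambda_F(U'(y))$, for every $y<b'$. Lifts exist whenever $d$ takes each value at least $|\Lambda_F|$ times.

\begin{lemma}\label{substitution}
Let $\Sigma$ be a system of type $(F,b)$, and suppose that a lift $(U,D)$ has been chosen for each $U'$. Then
\[\Sigma'(U',A')=\Sigma\bigl(U,(A'\circ d)\cup D\bigr)\]
defines a system of type $(F',b')$.
\end{lemma}

\begin{proof}
We check that $(U,(A'\circ d)\cup D)$ is an option. It takes values in $\Lambda_F$ because $A'\circ d\subseteq U'\circ d\subseteq U$. Given $(u,a)\in\Lambda_F$, pick $y$ with $(U',A')(y)=(u\cap F',a\cap F')$, and then $x\in d^{-1}(y)$ with $(U,D)(x)=(u,a\setminus F')$. The value at $x$ is then $(u,a)$. Finally,
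\[\Sigma'(U',A')(k)=A'(d(c(k)))\cup D(c(k))\cup w_U(k),\]
where the last two sets are disjoint from $F'$ and depend only on $U'$ and $k$.
\end{proof}

\begin{lemma}\label{rich}
Let $(F,b)$ and $\tau'=(F',b')$ be types with $F'\subseteq F$.
\begin{enumerate}[(1)]
\item If $O$ is $(F,b)$-rich and $b\geq b'|\Lambda_F|$ then $O$ is $\tau'$-rich.
\item If $O$ is $(F,bb'|\Lambda_F|)$-rich then $O^{\tau'}$ is $(F,b)$-rich.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate from Lemma \ref{substitution}. For (2), let $\Sigma$ witness the hypothesis, and let $\rho:bb'|\Lambda_F|\to b$ take each value $b'|\Lambda_F|$ times. Then $Y\mapsto\Sigma(Y\circ\rho)$ is a system of type $(F,b)$. So it suffices to show that $\Sigma(Y_0)\in O^{\tau'}$ whenever the option $Y_0=(U_0,A_0)$ takes each value at least $b'|\Lambda_F|$ times.

Let $Y_0'=(U_0',A_0')$ be an option of type $\tau'$. Choose $d$ so that, for each $(u,a)\in\Lambda_F$, it maps $Y_0^{-1}(u,a)$ onto $(Y_0')^{-1}(u\cap F',a\cap F')$, taking each of these values at least $|\Lambda_F|$ times there. As $\Lambda_{F'}\subseteq\Lambda_F$, the map $d$ takes every value in $b'$ at least $|\Lambda_F|$ times, so all $U'$ have lifts.

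Moreover $(U_0,A_0\setminus F')$ is a lift of $U_0'$. Indeed, it maps $d^{-1}(y)$ into $\Lambda_F(U_0'(y))$. And if $(u,a)\in\Lambda_F(U_0'(y))$, then some $x\in d^{-1}(y)$ has $Y_0(x)=(u,a\cup A_0'(y))$. We also have $A_0'\circ d=A_0\cap F'$. So with this lift for $U_0'$, and any lifts for the other $U'$, Lemma \ref{substitution} gives a system $\Sigma'$ with range in $O$ and $\Sigma'(Y_0')=\Sigma(Y_0)$.
\end{proof}

Call a sequence $(O_n)$ of sets of patterns \emph{rich} if, for every type $\tau$, all but finitely many $O_n$ are $\tau$-rich. By Lemma \ref{rich}(1), it is enough to check this for the types $(F,b)$ with $F$ in a cofinal family of finite subsets of $\hat J$. By Lemma \ref{rich}(2), if $(O_n)$ is rich then so is $(O_n^\tau)$, for every type $\tau$.

\section{The Forcing Construction}

\begin{definition}
A condition $p\in\Q$ consists of
\begin{itemize}
\item a countable set $J_p\subseteq\omega_2$ and a complex $\HH_p$ on $J_p$,
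\item a partition of $\N$ into non-empty finite intervals $I^p_0<I^p_1<\ldots$, and
\item non-empty finite sets $O^p_n$ of patterns on $I^p_n$ which form a rich sequence.
\end{itemize}
The pairs $(I^p_n,O^p_n)$ are the blocks of $p$, and the numbers $\min I^p_n$ are its cuts. We let $[p]$ be the set of functions $x$ on $\N$ with $x\res I^p_n\in O^p_n$ for all $n$. We put $q\leq p$ if
\begin{itemize}
\item $J_q\supseteq J_p$ and $\{u\in\HH_q:u\subseteq\hat J_p\}=\HH_p$,
\item every cut of $q$ is a cut of $p$, and
\item $x\cap\hat J_p\in[p]$ for all $x\in[q]$.
\end{itemize}
\end{definition}

There is a condition with $J_p=\emptyset$. Since systems can be concatenated, we may extend any condition by merging consecutive blocks into longer finite blocks, without changing $[p]$. If $e$ is a cut of $p$, let $[p]_e=\{x\res e:x\in[p]\}$, which is a finite set. For $o\in[p]_e$, we obtain $p^o\leq p$ by replacing the blocks below $e$ with the single block $([0,e),\{o\})$. When $e=0$ we let $p^o=p$.

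\begin{lemma}\label{dense}
For each $\alpha<\omega_2$, the conditions $q$ with $\alpha\in J_q$ are dense.
\end{lemma}

\begin{proof}
Suppose $\alpha\notin J_p$. Let $J_q=J_p\cup\{\alpha\}$, and let $\HH_q$ consist of the finite $u\subseteq\hat J_q$ with $u\cap\hat J_p\in\HH_p$. Keep the intervals of $p$. Let $O^q_n$ consist of the patterns $o$ such that $o\cap\hat J_p\in O^p_n$ and $o\setminus\hat J_p\subseteq\{\alpha\}\times n$.

Given a type $(F,b)$ for $q$, put $F_0=F\cap\hat J_p$. For large $n$ we have $F\setminus F_0\subseteq\{\alpha\}\times n$, and $O^p_n$ includes the range of a system of type $(F_0,b)$, given by $c$ and $w$, say. If $(U,A)$ is an option of type $(F,b)$, then $(U\cap F_0,A\cap F_0)$ is one of type $(F_0,b)$. So $\Sigma(U,A)(k)=A(c(k))\cup w_{U\cap F_0}(k)$ defines a system with range in $O^q_n$.
\end{proof}

By Lemma \ref{dense} and the density of conditions of the form $p^o$, a generic filter determines a unique sequence of sets $s(k)\subseteq\omega_2\times\N$ such that $(s\cap\hat J_p)\res I^p_n\in O^p_n$, for all $p$ in the filter and all $n$. We define
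\[g_\alpha(k)=\begin{cases}\min\{v:(\alpha,v)\in s(k)\}&\text{if this set is non-empty,}\\ k&\text{otherwise.}\end{cases}\]

The next lemma shows that $g_\alpha$ can be made slow in several ways, on sets whose complements hardly overlap.

\begin{lemma}\label{slowing}
Let $p\in\Q$ and $\alpha\in J_p$, let $f$ be a gauge, and let $m\geq3$. There are conditions $p_t\leq p$ and sets $X_t\subseteq\N$, for $t<m$, such that
\begin{enumerate}[(1)]
\item $p_t$ forces that $g_\alpha$ is $f$-slow on $X_t$, and
\item all but finitely many $k\in\N$ belong to at least $m-2$ of the sets $X_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
After merging blocks, we may assume that the blocks $(I_n,O_n)$ of $p$ satisfy $f(\max I_n)<\min I_{n+2}$. Write $\hat J_p$ as an increasing union of finite sets $F_j$, and let $b_j=(j+1)|\Lambda_{F_j}|$. For each $u\in\HH_p$ with $u\subseteq F_j$, use \eqref{complex} to choose
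\[z_j(u)\in(\{\alpha\}\times\N)\setminus F_j\qquad\text{with}\qquad u\cup\{z_j(u)\}\in\HH_p.\]
Take $M_0<M_1<\ldots$ such that all the points $z_j(u)$ lie in $\{\alpha\}\times M_j$, and put $G_j=F_j\cup(\{\alpha\}\times M_j)$.

As $(O_n)$ is rich, there are $n_0$ and a non-decreasing unbounded sequence $(j(n))_{n\geq n_0}$ with the following properties. For $n\geq n_0$ we have $f(M_{j(n)})\leq\min I_n$, and $O_n$ includes the range of a system $\Sigma_n$ of type
\[(G_{j(n)},m\ell_n),\qquad\text{where }\ell_n=b_{j(n)}|\Lambda_{G_{j(n)}}|.\]
Let $c_n:I_n\to m\ell_n$ be the function appearing in $\Sigma_n$. Partition $m\ell_n$ into sets $B_{n,t}$ of size $\ell_n$, for $t<m$.

Fix $t<m$. By a \emph{run} we mean a set of $m$ consecutive integers whose first element $n_1$ satisfies $n_1\geq n_0$ and $n_1\equiv t\pmod m$. Fix a run and put $j=j(n_1)$. For each $n$ in the run, choose $d:m\ell_n\to b_j$ which is $0$ outside $B_{n,t}$ and takes each value at least $|\Lambda_{G_{j(n)}}|$ times on $B_{n,t}$. Then each first coordinate $U'$ of an option of type $(F_j,b_j)$ has a lift whose value everywhere outside $B_{n,t}$ is
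\[(u\cup\{z_j(u)\},\{z_j(u)\}),\qquad\text{where }u=U'(0).\]
Apply Lemma \ref{substitution} to $\Sigma_n$ with these lifts, and concatenate the resulting systems over the run. We obtain a system $\Sigma'$ of type $(F_j,b_j)$ such that
\begin{equation}\label{constant}
\Sigma'(U',A')(k)\cap G_j=A'(0)\cup\{z_j(U'(0))\}
\end{equation}
whenever $n$ is in the run and $k\in I_n\setminus c_n^{-1}[B_{n,t}]$.

Form $p_t$ from $p$ by replacing the blocks of each run with a single block, whose patterns are the range of $\Sigma'$. By Lemma \ref{rich}(1) this is a condition, and $p_t\leq p$. Let $X_t$ be the union of the sets $I_n\setminus c_n^{-1}[B_{n,t}]$, over all $n$ which lie in a run but are not its first element.

By \eqref{constant}, $p_t$ forces that $g_\alpha$ is constant, and less than $M_j$, on the part of $X_t$ which comes from a given run. Each $k$ in that part satisfies $f(M_j)\leq k$. If $k<k'$ are elements of $X_t$ from different runs, then a whole interval $I_n$ lies between them, and so $k'>f(k)$. This proves (1). For (2), note that if $n$ is large and $k\in I_n\setminus X_t$, then $t\equiv n\pmod m$ or $c_n(k)\in B_{n,t}$.
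\end{proof}

A bijection of $J_p$ onto another subset of $\omega_2$ acts on $\hat J_p$, and so carries $p$ to an \emph{isomorphic} condition. We call $p_0,\ldots,p_{m-1}$ \emph{twins over $R$} if any two of the sets $J_{p_t}$ intersect in $R$, and there are bijections $\pi_t:J_{p_t}\to J_{p_0}$ which fix $R$ pointwise and carry $p_t$ to $p_0$. We always take $\pi_0$ to be the identity.

\begin{lemma}\label{twins}
Twins $p_0,\ldots,p_{m-1}$ over $R$ have a common extension. Moreover, given $S\in\Z$ and $\alpha_t\in J_{p_t}\setminus R$, for $t<m$, there is a common extension which forces that
\[\{k\in\N:(\alpha_t,v)\in s(k)\text{ and }(\alpha_{t'},v')\in s(k)\}\]
is finite, for all $t\neq t'$ and all $v,v'\in S$.
\end{lemma}

\begin{proof}
Let $J=\bigcup_tJ_{p_t}$, and let $\pi:\hat J\to\hat J_{p_0}$ be induced by $\bigcup_t\pi_t$. Let $\HH$ consist of the finite $u\subseteq\hat J$ such that $\pi[u]\in\HH_{p_0}$ and $u$ meets at most one of the sets $\{\alpha_t\}\times S$. For the first assertion of the lemma, omit the latter requirement. The trace of $\HH$ on $\hat J_{p_t}$ is $\HH_{p_t}$. Also $\HH$ satisfies \eqref{complex}, because a set outside $\Z$ remains outside $\Z$ when $S$ is removed from it.

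Twins have the same intervals $I_n$. Let $O_n$ be the finite set of patterns $o$ on $I_n$ with $o\cap\hat J_{p_t}\in O^{p_t}_n$ for all $t$. It is non-empty, as it contains the preimage under $\pi$ of each pattern in $O^{p_0}_n$.

To see that $(O_n)$ is rich, it suffices to consider types $(F,b)$ with $F=\pi^{-1}[F_0]$, for finite $F_0\subseteq\hat J_{p_0}$. For large $n$, the set $O^{p_0}_n$ includes the range of a system $\Sigma_0$ of type $(F_0,b)$, given by $c$ and $w$, say. For an option $(U,A)$ of type $(F,b)$, put
\[\bar U(y)=\pi[U(y)],\qquad A_t(y)=\pi[A(y)\cap\hat J_{p_t}].\]
Each $(\bar U,A_t)$ is an option of type $(F_0,b)$. Indeed, it maps into $\Lambda_{F_0}$. It is onto because, for $(u,a)\in\Lambda_{F_0}$, the copy of $(u,a)$ in $\hat J_{p_t}$ is a value of $(U,A)$. Now
\[\Sigma(U,A)(k)=A(c(k))\cup\pi^{-1}[w_{\bar U}(k)]\]
defines a system of type $(F,b)$. The map $\pi_t$ carries $\Sigma(U,A)\cap\hat J_{p_t}$ to $\Sigma_0(\bar U,A_t)$, so the range of $\Sigma$ lies in $O_n$. We have thus defined a common extension $q$.

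Finally, let $u=\{(\alpha_t,v),(\alpha_{t'},v')\}$ be as in the statement, and let $r\leq q$. Then $u\notin\HH_r$. So no pattern $o$ in the range of a system for $r$ of type $(F,b)$, with $F\supseteq u$, has $u\subseteq o(k)$ for any $k$. We may therefore delete all patterns with $u\subseteq o(k)$ for some $k$ from all but finitely many blocks of $r$, and still have a condition. This condition forces that $u\subseteq s(k)$ for only finitely many $k$. As $r\leq q$ was arbitrary, $q$ forces the same.
\end{proof}

\section{The Model}

Let $\PP$ be the countable support product of $\omega_2$ copies of $\Q$. Its conditions are the functions from countable subsets of $\omega_2$ to $\Q$, and $q\leq p$ if $\dom q\supseteq\dom p$ and $q(i)\leq p(i)$ for all $i\in\dom p$. We write $s_i$ and $g_{i,\alpha}$ for the objects added at coordinate $i$. The ground model is denoted by $V$, and $\omega_2$ always means $\omega_2^V$.

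Suppose that $K\subseteq\dom p$ is finite, and that $e_i$ is a cut of $p(i)$ and $o_i\in[p(i)]_{e_i}$, for each $i\in K$. We then write $p^{\bar o}$ for the result of replacing each $p(i)$ with $p(i)^{o_i}$. For fixed $K$ and $(e_i)$, the finitely many conditions $p^{\bar o}$ are predense below $p$.

We say that $r\in\Q$ is \emph{$\tau$-ready} at a cut $e$ if $(O^r_n)^\tau\neq\emptyset$ whenever $\min I^r_n\geq e$. This holds at all sufficiently large cuts, by Lemma \ref{rich}(2). If $\tau=(\emptyset,b)$ then there is only one option, and it holds at every cut.

\begin{lemma}\label{step}
Let $p\in\PP$, let $\D\subseteq\PP$ be dense and open, and let $K\subseteq\dom p$ be finite. For $i\in K$, let $\tau_i$ and $\tau_i'$ be types for $p(i)$, and let $p(i)$ be $\tau_i$-ready at the cut $e_i$. Then there are $q\leq p$ and cuts $e_i'>e_i$ of $q(i)$ such that, for $i\in K$,
\begin{enumerate}[(a)]
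\item the blocks of $q(i)$ below $e_i$ are those of $p(i)$, each padded with a fixed pattern on the ordinals in $J_{q(i)}\setminus J_{p(i)}$,
\item the next block of $q(i)$ has interval $[e_i,e_i')$, and its patterns form the range of a system of type $\tau_i$, and
\item $q(i)$ is $\tau_i'$-ready at $e_i'$.
\end{enumerate}
Moreover, $q^{\bar o}\in\D$ for all $\bar o\in\prod_{i\in K}[q(i)]_{e_i'}$.
\end{lemma}

\begin{proof}
Consider the finitely many tuples $\xi=(o_i,Y_i)_{i\in K}$, where $o_i\in[p(i)]_{e_i}$ and $Y_i$ is an option of type $\tau_i$. We treat them one at a time, constructing conditions $p=p_0\geq p_1\geq\ldots$. For $i\in K$, the condition $p_l(i)$ will satisfy (a). Its next block will be the range of a system $\Sigma^l_i$ of type $\tau_i$ on an interval $[e_i,e^l_i)$, and it will be $\tau_i$-ready at $e^l_i$. At the start $e^0_i=e_i$, and this block is absent. Each tuple $\xi$ determines an element $\xi[l]$ of $\prod_{i\in K}[p_l(i)]_{e^l_i}$, whose $i$-th entry is the padded version of $o_i$ followed by $\Sigma^l_i(Y_i)$.

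Suppose that $p_l$ is given and that $\xi=(o_i,Y_i)_{i\in K}$ is the next tuple. Start from $p_l^{\xi[l]}$ and, for each $i\in K$, replace the set $O$ of patterns of every block beyond $e^l_i$ with $O^{\tau_i}$. This gives a condition, by readiness and Lemma \ref{rich}(2). Extend it to some $r\in\D$. For $i\in K$, choose a cut $e^{l+1}_i>e^l_i$ of $r(i)$ at which $r(i)$ is both $\tau_i$-ready and $\tau_i'$-ready. Choose $x_i\in[r(i)]_{e^{l+1}_i}$, and put
\[y_i=x_i\cap\hat J_{p_l(i)},\qquad z_i=x_i\setminus\hat J_{p_l(i)}.\]

Below $e^l_i$, the pattern $y_i$ is the $i$-th entry of $\xi[l]$. On each block $(I,O)$ of $p_l(i)$ with $I\subseteq[e^l_i,e^{l+1}_i)$, we have $y_i\res I\in O^{\tau_i}$. So there is a system of type $\tau_i$ with range in $O$ which sends $Y_i$ to $y_i\res I$. Concatenate $\Sigma^l_i$ with these systems, and pad the result with the restriction of $z_i$, to get $\Sigma^{l+1}_i$.

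Let $p_{l+1}(i)$ have the same set of ordinals and the same complex as $r(i)$. Its blocks are those of $p_l(i)$ below $e_i$, padded with the restrictions of $z_i$, then the range of $\Sigma^{l+1}_i$, and then the blocks of $r(i)$ beyond $e^{l+1}_i$. Outside $K$, let $p_{l+1}$ agree with $r$. Then $p_{l+1}\leq p_l$ and
\[p_{l+1}^{\xi[l+1]}=r^{\bar x}\in\D.\]
We also have $p_{l+1}^{\eta[l+1]}\leq p_l^{\eta[l]}$ for every tuple $\eta$, so the tuples already treated still give conditions in $\D$. Let $q$ be the condition reached when all tuples have been treated.
\end{proof}

We can now prove the Sacks property. Put $N(n)=3^{n^43^n}$.

\begin{proposition}\label{sacks}
If $p\in\PP$ forces that $\dot h$ is a function from $\N$ into $V$, then there are $q\leq p$ and sets $Z_n$ with $|Z_n|\leq N(n)$ such that $q$ forces $\dot h(n)\in Z_n$, for all $n\geq1$.
\end{proposition}

\begin{proof}
We construct $p=p_1\geq p_2\geq\ldots$ and increasing sets $K_n\subseteq\dom p_n$ with $|K_n|\leq n$, starting from $K_1=\emptyset$. For $i\in K_n$ we also construct sets $F^i_n\subseteq\hat J_{p_n(i)}$ with $|F^i_n|\leq n$, and cuts $e^i_n$ at which $p_n(i)$ is $\tau^i_n$-ready, where $\tau^i_n=(F^i_n,n3^n)$.

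At stage $n$, first obtain $F^i_{n+1}$, for $i\in K_n$, by adding at most one point of $\hat J_{p_n(i)}$ to $F^i_n$. Then apply Lemma \ref{step} to $p_n$, $K_n$, $\tau^i_n$, $\tau^i_{n+1}$, $e^i_n$ and the set of conditions which decide $\dot h(n)$. This gives $p_{n+1}$ and the cuts $e^i_{n+1}$. Lastly, obtain $K_{n+1}$ by adding at most one new $i\in\dom p_{n+1}$ to $K_n$, and put $F^i_{n+1}=\emptyset$ and $e^i_{n+1}=0$ for this $i$. By bookkeeping we arrange that
\[\bigcup_nK_n=\bigcup_n\dom p_n\qquad\text{and}\qquad\bigcup_nF^i_n=\bigcup_n\hat J_{p_n(i)}\quad\text{for each }i.\]

For $i\in\bigcup_nK_n$, let $J_{q(i)}$ and $\HH_{q(i)}$ be the unions of the $J_{p_n(i)}$ and of the $\HH_{p_n(i)}$. The latter is a complex, since each instance of \eqref{complex} already holds at some stage. The block on $[e^i_n,e^i_{n+1})$, once created, is only ever changed by padding. Let the blocks of $q(i)$ be these blocks, with all their later paddings. The patterns on $[e^i_n,e^i_{n+1})$ then form the range of a system of type $\tau^i_n$. So $q(i)$ is a condition, by Lemma \ref{rich}(1).

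For $i\in K_l$, the blocks of $q(i)$ below $e^i_l$ are those of $p_l(i)$, padded. As $e^i_l\to\infty$, it follows that $q\leq p_n$ for all $n$. It also follows that $q^{\bar o}$ decides $\dot h(n)$ for every
\[\bar o\in\prod_{i\in K_n}[q(i)]_{e^i_{n+1}}.\]
This product involves at most $n^2$ blocks, each with at most $(3^n)^{n3^n}$ patterns, so it has at most $N(n)$ elements. Let $Z_n$ be the set of values decided in this way.
\end{proof}

\begin{lemma}\label{covering}
In any $\PP$-generic extension, every gauge is bounded by a gauge in $V$, and every $S\in\Z$ is included in an element of $\Z\cap V$.
\end{lemma}

\begin{proof}
By Proposition \ref{sacks}, every function from $\N$ to $\N$ is bounded by one in $V$, which gives the first assertion. Hence, given $S\in\Z$, there is an increasing sequence $(m_n)_{n\geq1}$ in $V$ such that
\begin{equation}\label{density}
2^{-l}|S\cap L_l|\leq\frac1{nN(n)}\qquad\text{whenever }m_n\leq l<m_{n+1}.
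\end{equation}
Apply Proposition \ref{sacks} to $h(n)=S\cap\bigcup\{L_l:m_n\leq l<m_{n+1}\}$. We may assume that every element of $Z_n$ is a subset of this union of intervals and obeys \eqref{density}. Then $\bigcup_{l<m_1}L_l\cup\bigcup_n\bigcup Z_n$ lies in $V$ and includes $S$. Its relative size in $L_l$ is at most $1/n$ for $m_n\leq l<m_{n+1}$, so it belongs to $\Z$.
\end{proof}

\begin{lemma}\label{delta}
Assume CH. Any family $(p_\xi)_{\xi<\omega_2}$ in $\PP$ has a subfamily of size $\aleph_2$ such that
\begin{enumerate}[(1)]
\item the domains form a $\Delta$-system, with root $\Delta$ say, and
\item for each $i\in\Delta$ there is a countable set $R_i$ such that any finitely many of the $p_\xi(i)$ are twins over $R_i$.
\end{enumerate}
In particular, any finitely many members of the subfamily have a common extension which leaves each of them unchanged at the coordinates outside $\Delta$.
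\end{lemma}

\begin{proof}
Apply the $\Delta$-system lemma to the countable sets
\[\dom p_\xi\cup\{(i,\alpha):i\in\dom p_\xi,\ \alpha\in J_{p_\xi(i)}\}.\]
This gives (1), and roots $R_i$ for the sets $J_{p_\xi(i)}$ with $i\in\Delta$. Enumerate each $J_{p_\xi(i)}\setminus R_i$ by an initial segment of $\N$. Then $(p_\xi(i))_{i\in\Delta}$, up to isomorphisms fixing the $R_i$ pointwise, is coded by a real. By CH, $\aleph_2$ of the conditions have the same code, which gives (2). The last assertion follows from Lemma \ref{twins}.
\end{proof}

\begin{theorem}\label{forcing}
Assume CH. Then $\PP$ forces $(*)$.
\end{theorem}

\begin{proof}
Let $p$ force that $\dot\nu$ is a measure on $\N$.

\medskip
\emph{Step 1. The condition $p$ forces that, for some $i<\omega_2$, all the functions $g_{i,\alpha}$ are $\dot\nu$-slow.}

Suppose some $p'\leq p$ forces the opposite. By Lemmas \ref{dense} and \ref{covering}, for each $i<\omega_2$ we can find $p_i\leq p'$ with $i\in\dom p_i$, an ordinal $\alpha_i\in J_{p_i(i)}$, a gauge $f_i\in V$ and $m_i\geq3$ such that $p_i$ forces
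\[g_{i,\alpha_i}\text{ is not $f_i$-slow on any set of $\dot\nu$-measure at least }1-2/m_i.\]
By CH, we may pass to $\aleph_2$ indices for which $f_i=f$ and $m_i=m$ are constant, and the pairs $(p_i(i),\alpha_i)$ are all isomorphic. Apply Lemma \ref{delta}, and take distinct indices $i_0,\ldots,i_{m-1}$ from the resulting subfamily which lie outside $\Delta$. The conditions $p_{i_t}$ have a common extension $q$ with $q(i_t)=p_{i_t}(i_t)$ for all $t<m$.

Apply Lemma \ref{slowing} to one of the isomorphic pairs, obtaining $m$ extensions and sets $X_0,\ldots,X_{m-1}$. For each $t$, replace $q(i_t)$ with the isomorphic copy of the $t$-th extension. The resulting condition forces that $g_{i_t,\alpha_{i_t}}$ is $f$-slow on $X_t$, for every $t<m$. It also forces $\sum_t\dot\nu(X_t)\geq m-2$, and hence that $\dot\nu(X_t)\geq1-2/m$ for some $t$. This contradicts the choice of the $p_{i_t}$.

\medskip
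\emph{Step 2. For each $i<\omega_2$, the condition $p$ forces that if all the $g_{i,\alpha}$ are $\dot\nu$-slow, then one of them satisfies $\dot\nu(g_{i,\alpha}^{-1}[S])=0$ for all $S\in\Z$.}

Suppose some $p'\leq p$ forces that all the $g_{i,\alpha}$ are $\dot\nu$-slow and that none of them has this property. By Lemmas \ref{dense} and \ref{covering}, for each $\alpha<\omega_2$ we can find $p_\alpha\leq p'$ with $i\in\dom p_\alpha$ and $\alpha\in J_{p_\alpha(i)}$, a set $S_\alpha\in\Z\cap V$ and $m_\alpha\geq2$ such that $p_\alpha$ forces
\[\dot\nu(g_{i,\alpha}^{-1}[S_\alpha])>1/m_\alpha.\]
By CH, we may pass to $\aleph_2$ indices for which $S_\alpha=S$ and $m_\alpha=m$ are constant. Apply Lemma \ref{delta}, noting that $i\in\Delta$, and take distinct indices $\alpha_0,\ldots,\alpha_{m-1}$ from the resulting subfamily which lie outside $R_i$. Form a common extension $q$ of the $p_{\alpha_t}$, using the second part of Lemma \ref{twins} at coordinate $i$.

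Work in an extension by a generic filter containing $q$, and fix $t\neq t'$. By the choice of $q$, there is a gauge $f$ such that, for $v,v'\in S$,
\begin{equation}\label{apart}
(\alpha_t,v),(\alpha_{t'},v')\in s_i(k)\quad\Rightarrow\quad k<f(\max(v,v')).
\end{equation}
Suppose that both $g_{i,\alpha_t}$ and $g_{i,\alpha_{t'}}$ are $f$-slow on $X$. Let $k\in X$, and let $v$ and $v'$ be their values at $k$. Then $f(\max(v,v'))\leq k$. In particular $v,v'<k$, so both $(\alpha_t,v)$ and $(\alpha_{t'},v')$ belong to $s_i(k)$. By \eqref{apart}, $v$ and $v'$ are not both in $S$.

As $X$ can be taken to have measure arbitrarily close to $1$, the $m$ sets $g_{i,\alpha_t}^{-1}[S]$ have pairwise intersections of measure zero. But each of them has measure greater than $1/m$, a contradiction.

\medskip
The two steps together give $(*)$.
\end{proof}

Although we do not need it, $\PP$ preserves cardinals under CH. It preserves $\aleph_1$ by Proposition \ref{sacks}, and it has the $\aleph_2$-chain condition by Lemma \ref{delta}.

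\begin{theorem}\label{main}
If ZFC is consistent, then it remains so with the following statement added: any countably many singular pure states on $\B(\ell_2)$ are multiplicative on a common non-atomic masa. Consequently the statement ``every pure state on $\B(\ell_2)$ is multiplicative on some masa'' is independent of ZFC.
\end{theorem}

\begin{proof}
Force with $\PP$ over a model of CH, and apply Theorems \ref{forcing} and \ref{masa}. This proves the first assertion. A pure state which is not singular is a vector state, and it is multiplicative on the atomic masa of any orthonormal basis containing that vector. So in the extension every pure state is multiplicative on some masa. On the other hand, Akemann and Weaver \cite{akemann-weaver} proved that under CH there is a pure state on $\B(\ell_2)$ which is multiplicative on no masa.
\end{proof}

\end{document}
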